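# The complete Pollicott–Ruelle spectrum of a compact hyperbolic manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dyatlov, Faure and Guillarmou computed the Pollicott–Ruelle resonances of a compact hyperbolic $(n+1)$-manifold outside the set $-\frac n2-\frac12\mathbb N_0$. We remove this restriction and determine the Jordan normal form of the generator at every resonance, in every dimension. We also prove an absolutely convergent resonance expansion of correlations with arbitrary exponential remainder. Finally, we determine the Jordan form in all bands for homogeneous vector bundles over compact rank one locally symmetric spaces.

## 1. Introduction

### 1.1. Setting

Let $M$ be a closed connected oriented hyperbolic manifold of dimension $n+1\ge2$, and let $X$ generate the geodesic flow on $SM$. For $\operatorname{Re}\lambda>0$ put
$$R(\lambda)=(X+\lambda)^{-1}=\int_0^\infty e^{-\lambda t}e^{-tX}\,dt\quad\text{on }L^2(SM).$$
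We use the following standard facts ([FS], [DG]; see [KW, §1.1]). The family $R(\lambda):C^\infty\to\mathcal D'$ continues meromorphically to $\mathbb C$. Its poles are the *resonances*. Its residue $\Pi_\lambda$ has finite rank, commutes with $X$, and has range
$$\mathcal R(\lambda)=\{u\in\mathcal D':\ (X+\lambda)^ju=0\text{ for some }j,\ \operatorname{WF}(u)\subset E_u^*\}.$$
Here $E_u^*$ is the annihilator of the flow and unstable directions. The same facts hold in variable negative curvature, and for the lift of $X$ to a Hermitian bundle by a unitary connection.

The *algebraic multiplicity* of $\lambda$ is $\dim\mathcal R(\lambda)$. The *geometric multiplicity* is the dimension of $\operatorname{Res}_X(\lambda)=\mathcal R(\lambda)\cap\ker(X+\lambda)$.

Let $\operatorname{Eig}^k(\sigma)$ be the space of trace-free, divergence-free symmetric $k$-tensors $f$ on $M$ with $\nabla^*\nabla f=\sigma f$. We regard $f$ as the function $f_x(\xi,\dots,\xi)$ on $SM$.

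### 1.2. Previous results

Dyatlov, Faure and Guillarmou [DFG, Theorems 2 and 3] proved that for $\lambda\notin-\frac n2-\frac12\mathbb N_0$ both multiplicities equal
$$\sum_{k,\ell\ge0}\dim\operatorname{Eig}^k\Big(\tfrac{n^2}4+k-\big(\lambda+\tfrac n2+k+2\ell\big)^2\Big).\tag{1}$$
When $\lambda\in-2\mathbb N$, the terms with $k+2\ell=-\lambda$ are omitted. The best further results that I know of are these.

* **Surfaces.** Guillarmou, Hilgert and Weich [GHW1] treated all $\lambda$ for $n=1$. Faure [F] recently gave an explicit Hilbert space model of the flow in this case.
* **The first band.** States annihilated by the unstable derivatives were described on all compact rank one spaces in [GHW2], at exceptional parameters by Arends and Hilgert [AH], and for bundles at generic parameters by Küster and Weich [KW]. The results on Jordan blocks in [GHW2, KW] concern this band only. For the higher bands, [KW] locates the non-real resonances on vertical lines.
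* **Dimension three.** Cekić, Delarue, Dyatlov and Paternain [CDDP] found $b_1(M)$ Jordan blocks at zero for the Lie derivative on 2-forms.
* **Zeta functions.** The divisors of Selberg zeta functions [BO, J] carry information on algebraic multiplicities, but do not record Jordan blocks.
* **Expansions.** The expansion of correlations in [DFG, Theorem 4] stops before the first band. Faure and Tsujii [FT, Corollary 5.4] include the first band, for suitably pinched contact Anosov flows.

### 1.3. New results

For $(k,\sigma)\neq(0,0)$ set
$$\nu=\sqrt{\tfrac{n^2}4+k-\sigma},\qquad \Sigma^\pm_{k,\sigma}=-\tfrac n2-k\pm\nu-2\mathbb N_0 .$$
The choice of square root is immaterial.

**Theorem 1.** We have $\mathcal R(0)=\mathbb C1$. For every $\lambda\in\mathbb C\setminus\{0\}$, the Jordan form of $X$ on $\mathcal R(\lambda)$ is as follows. Each $(k,\sigma)\ne(0,0)$ contributes

* $\dim\operatorname{Eig}^k(\sigma)$ blocks of size one if $\lambda$ lies in exactly one of $\Sigma^+_{k,\sigma}$, $\Sigma^-_{k,\sigma}$;
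* $\dim\operatorname{Eig}^k(\sigma)$ blocks of size two if $\lambda$ lies in both.

There are no other blocks. Orthogonal projection onto the eigentensors is an isomorphism
$$\operatorname{Res}_X(\lambda)\longrightarrow\bigoplus_{(k,\sigma)\ne(0,0):\ \lambda\in\Sigma^+_{k,\sigma}\cup\Sigma^-_{k,\sigma}}\operatorname{Eig}^k(\sigma).\tag{2}$$

Thus at every $\lambda\ne0$ the geometric multiplicity is given by (1), provided the constants are discarded and an eigenspace occurring twice is counted once. Blocks of size two occur only at $\lambda=-\frac n2-j$ with $j\in\mathbb N_0$. Their number, again with the constants discarded, is
$$\sum_{k,\nu,\ell\in\mathbb N_0,\ k+\nu+2\ell=j}\dim\operatorname{Eig}^k\big(\tfrac{n^2}4+k-\nu^2\big).$$
On surfaces only the threshold $\nu=0$ can contribute. In higher dimensions positive integers $\nu$ contribute too, and the topology can force Jordan blocks.

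**Corollary.** If $n$ is even, each of the points $-n,-n-2,-n-4,\dots$ carries at least $b_1(M)$ blocks of size two. In particular, Jordan blocks occur in every odd dimension $\ge3$. If $n=2$, all blocks at negative integers have size two, and $\mathcal R(-2)$ consists of exactly $b_1(M)$ of them.

Two known cases provide checks. For $n=1$, Theorem 1 and Riemann–Roch give multiplicity $j^2|\chi(M)|+2$ at $-j$, in agreement with [GHW1]. For $n=2$, the 2-forms contain a trivial line bundle on which the Lie derivative is $X-2$, so our blocks at $-2$ are those of [CDDP].

**Theorem 2.** Let $B>0$, and suppose that no resonance has real part $-B$. This excludes a discrete set of $B$. Put $s=3B+17$. For $u,v\in C^\infty(SM)$ and $t\ge0$,
$$\langle e^{-tX}u,v\rangle=\sum_{\operatorname{Re}\lambda>-B}e^{\lambda t}\Big(\langle\Pi_\lambda u,v\rangle-t\langle(X+\lambda)\Pi_\lambda u,v\rangle\Big)+O\big(e^{-Bt}\|u\|_{H^s}\|v\|_{H^s}\big),$$
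and
$$\sum_{\operatorname{Re}\lambda>-B}\Big(|\langle\Pi_\lambda u,v\rangle|+|\langle(X+\lambda)\Pi_\lambda u,v\rangle|\Big)\le C\|u\|_{H^s}\|v\|_{H^s}.$$
The constants depend only on $M$ and $B$.

Theorem 3, stated in Section 4, covers real, complex, quaternionic and octonionic hyperbolic manifolds and all homogeneous bundles. It shows that Jordan blocks always have size at most two, and it counts them at every resonance. That count uses multiplicities of unitary representations rather than Laplace eigenvalues.

The proofs of Theorems 1 and 2 use neither Poisson transforms nor the main theorems of [DFG]. We split $L^2(SM)$ into cyclic subspaces for $X$, one for each eigentensor, and compute their spectral measures exactly.

## 2. Proof of Theorem 1

### 2.1. Commutation relations

Functions on $SM$ are $SO(n)$-invariant functions on the frame bundle, which is a compact quotient of $SO_0(1,n+1)$. Consider the left-invariant vector fields
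$$X=E_{01}+E_{10},\qquad Y_i=E_{0,i+1}+E_{i+1,0},\qquad Z_i=E_{1,i+1}-E_{i+1,1}\qquad(1\le i\le n),$$
where the $E_{ab}$ are elementary matrices. They satisfy $[X,Y_i]=Z_i$ and $[X,Z_i]=Y_i$. The operators
$$\Delta=-X^2-\sum_i Y_i^2,\qquad V=-\sum_i Z_i^2,\qquad \mathcal C=\Delta-V,\qquad L_\pm=-\sum_i(Y_i\pm Z_i)^2$$
commute with $SO(n)$, so they act on $C^\infty(SM)$. They are symmetric. The $L_\pm$ are the horocyclic Laplacians of [DFG, §4.3]. The two brackets give
$$[X,\mathcal C]=0,\qquad [X,L_\pm]=\pm2L_\pm,\qquad L_\pm=X^2+\mathcal C+2V\pm[X,V].\tag{3}$$

We recall the standard Fourier analysis in the fibres of $SM$ [GK]. The operator $V$ is the Laplacian of the fibres. Its eigenspace $\Omega_j\subset C^\infty(SM)$ with eigenvalue $v_j=j(j+n-1)$ consists of the trace-free symmetric $j$-tensors. The horizontal Laplacian $\Delta$ acts on $\Omega_j$ as $\nabla^*\nabla$. Moreover
$$X=X_++X_-,\qquad X_\pm:\Omega_j\to\Omega_{j\pm1},\qquad X_+^*=-X_-,$$
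and $X_-$ is a nonzero multiple of the divergence on each $\Omega_j$ with $j\geq1$.

The operator $\Lambda^2=1+\Delta+V$ is elliptic and positive. We use the Sobolev norms $\|u\|_s=\|\Lambda^su\|_{L^2}$. The algebraic span $\mathcal A$ of its eigenfunctions is dense in $C^\infty(SM)$.

Let $\mathcal B$ be the union of $L^2(SM)$-orthonormal bases of the spaces $\operatorname{Eig}^k(\sigma)$ with $(k,\sigma)\ne(0,0)$. To $f\in\mathcal B\cap\operatorname{Eig}^k(\sigma)$ attach
$$p=\tfrac n2+k+\nu,\qquad q=\tfrac n2+k-\nu,\qquad \gamma_f(z)=\Gamma\Big(\frac{z+p}2\Big)\Gamma\Big(\frac{z+q}2\Big),\qquad \mathcal E_f=\mathbb C[X]f .$$
Then
$$p+q=2k+n>0,\qquad pq=\sigma+v_k>0.$$
So $p,q$ are real or complex conjugate, and both have positive real part. Since $\sigma\ge0$, we also have
$$\operatorname{Re}p,\ \operatorname{Re}q\ \ge\ k-\sqrt k.\tag{4}$$
Let $r_f(\lambda)\in\{0,1,2\}$ be the order of the pole of $\gamma_f$ at $\lambda$. It is the number of signs for which $\lambda\in\Sigma^\pm_{k,\sigma}$.

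**Lemma 1.** For $f\in\mathcal B$ and every polynomial $P$,
$$L_\pm P(X)f=P(X\mp2)(X\mp p)(X\mp q)f.\tag{5}$$

*Proof.* Since $X_-f=0$, we have $Xf\in\Omega_{k+1}$. Hence
$$[X,V]f=(v_k-v_{k+1})Xf=-(p+q)Xf.$$
Also $(\mathcal C+2V)f=(\sigma+v_k)f=pqf$. The last identity in (3) now gives (5) for $P=1$. The general case follows from $L_\pm X=(X\mp2)L_\pm$. ∎

### 2.2. Spectral measures

**Lemma 2.** The spaces $\mathcal E_f$, $f\in\mathcal B$, are orthogonal to each other and to the constants. The spectral measure of $-iX$ at $f$ is
$$c_f\,\gamma_f(ix)\gamma_f(-ix)\,dx,$$
where $c_f>0$ normalizes the mass to one.

*Proof.* We have $\mathcal E_f\perp1$ because $f\perp1$ and $X1=0$.

Let $f,f'\in\mathcal B$ have parameters $p,q$ and $p',q'$, and put $\mu(P)=\langle P(X)f,f'\rangle$. Since $L_-$ is symmetric and $X$ is skew-symmetric, (5) gives
$$\mu\Big(P(z+2)(z+p)(z+q)-P(z)(z-p')(z-q')\Big)=0.\tag{6}$$
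For $P=z^j$, the argument of $\mu$ has degree exactly $j+1$, with leading coefficient $2j+p+q+p'+q'>0$. A linear functional on polynomials that satisfies (6) is therefore determined by its value at $1$. If $f\ne f'$, that value is zero, so $\mu=0$. This proves orthogonality.

Now take $f=f'$ and write $\gamma=\gamma_f$. We have
$$(z+p)(z+q)\gamma(z)=4\gamma(z+2).$$
The function $\gamma(z)\gamma(2-z)$ is holomorphic on $0\le\operatorname{Re}z\le2$. By Stirling's formula it decays exponentially there. Shifting the contour gives
$$\begin{aligned}\int_{i\mathbb R}P(z+2)(z+p)(z+q)\gamma(z)\gamma(-z)\,dz&=4\int_{2+i\mathbb R}P(z)\gamma(z)\gamma(2-z)\,dz\\&=\int_{i\mathbb R}P(z)(z-p)(z-q)\gamma(z)\gamma(-z)\,dz .\end{aligned}$$
So the functional $P\mapsto c_f\int P(ix)|\gamma(ix)|^2dx$ satisfies (6), and it equals $1$ at $P=1$. It is therefore $\mu$. The two measures have the same moments, and a positive measure with exponentially decaying density is determined by its moments. ∎

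This density is the weight of the symmetric continuous Hahn polynomials [AW].

**Lemma 3.** We have $\mathcal A=\mathbb C1\oplus\bigoplus_{f\in\mathcal B}\mathcal E_f$. Each $\mathcal E_f$ is invariant under all powers of $\Lambda$, and $\Lambda^2\ge1+\sigma+k^2$ on $\mathcal E_f$.

*Proof.* Let $F_j(c)=\Omega_j\cap\ker(\mathcal C-c)$. These are eigenspaces of $\nabla^*\nabla$, so they are finite-dimensional, and they span $\mathcal A$. Since $\mathcal C$ commutes with $X$ and $V$, we have $X_\pm F_j(c)\subset F_{j\pm1}(c)$. In particular $\mathcal E_f\subset\mathcal A$.

From $X_+^*=-X_-$ we get
$$F_j(c)=\operatorname{Eig}^j(c+v_j)\oplus X_+F_{j-1}(c).$$
For $u\in F_{j-1}(c)$, write $X_+u=Xu-X_-u$ with $X_-u\in F_{j-2}(c)$. By induction on $j$, the space $F_j(c)$ lies in the span of $1$ and those $\mathcal E_f$ for which $f$ has order at most $j$. This proves the decomposition. Together with Lemma 2, it also shows that $\mathcal E_f\perp\Omega_j$ for $j<k$.

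On $\mathcal E_f$, the operator $\mathcal C$ is the scalar $\sigma-v_k$. By (3),
$$V=\tfrac14(L_++L_-)-\tfrac12(X^2+\mathcal C),$$
so $V$ preserves $\mathcal E_f$ by (5). Hence $\Lambda^2=1+\mathcal C+2V$ preserves $\mathcal E_f$. So do all its powers, since $\mathcal E_f\subset\mathcal A$. Finally $V\ge v_k\ge k^2$ on $\mathcal E_f$, which gives the lower bound. ∎

### 2.3. The residues

For $\operatorname{Re}z>0$, Lemma 2 gives
$$\Phi_f(z):=\langle R(z)f,f\rangle=c_f\int_{\mathbb R}\frac{\gamma_f(ix)\gamma_f(-ix)}{z+ix}\,dx.$$
By deforming the contour, $\Phi_f$ continues holomorphically across the imaginary axis. For $\operatorname{Re}z<0$, the continuation equals the same integral plus $2\pi c_f\gamma_f(z)\gamma_f(-z)$. In that half-plane the integral is holomorphic, and $\gamma_f(-z)$ is holomorphic and nonzero. Thus *the order of the pole of $\Phi_f$ at any $\lambda$ is exactly $r_f(\lambda)$.*

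For a polynomial $S$, the difference $R(z)S(X)-S(-z)R(z)$ is polynomial in $z$. Write $\bar Q$ for the polynomial $Q$ with conjugated coefficients. By Lemma 2,
$$\langle R(z)P(X)f,Q(X)f'\rangle=\delta_{ff'}\big(P(-z)\bar Q(z)\Phi_f(z)+\text{a polynomial in }z\big).\tag{7}$$
Taking residues,
$$\langle\Pi_\lambda P(X)f,Q(X)f'\rangle=\delta_{ff'}\operatorname*{res}_{z=\lambda}P(-z)\bar Q(z)\Phi_f(z).\tag{8}$$

Let $\lambda\ne0$. Since $R(z)1=1/z$, we have $\Pi_\lambda1=0$, and the range of $\Pi_\lambda$ is orthogonal to $1$. The space $\mathcal A$ is dense in $C^\infty$, and $\Pi_\lambda$ is continuous of finite rank. Hence $\mathcal R(\lambda)=\Pi_\lambda\mathcal A$.

By density and (8), a finite sum $\sum_fP_f(X)f$ lies in $\ker\Pi_\lambda$ exactly when each $P_f(-z)\Phi_f(z)$ is holomorphic at $\lambda$. This means that $(X+\lambda)^{r_f(\lambda)}$ divides $P_f(X)$ for every $f$. We obtain an isomorphism of $\mathbb C[X]$-modules
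$$\mathcal R(\lambda)\cong\bigoplus_{f\in\mathcal B}\mathbb C[X]\big/(X+\lambda)^{r_f(\lambda)}.$$
This is the asserted Jordan form.

The vectors $u_f=\Pi_\lambda(X+\lambda)^{r_f(\lambda)-1}f$ with $r_f(\lambda)\ge1$ form a basis of $\operatorname{Res}_X(\lambda)$. By (8), $\langle u_f,f'\rangle$ vanishes for $f'\ne f$ and is nonzero for $f'=f$. This proves (2).

At $\lambda=0$ every $\Phi_f$ is holomorphic, so $\mathcal R(0)=\mathbb C1$. Theorem 1 is proved. ∎

*Proof of the Corollary.* By the Weitzenböck formula, $\operatorname{Eig}^1(n)$ is the space of harmonic 1-forms. For even $n$ it has $\nu=\frac n2-1$, so
$$\Sigma^+_{1,n}=-2-2\mathbb N_0,\qquad \Sigma^-_{1,n}=-n-2\mathbb N_0.$$
This gives the first assertion. Closed hyperbolic manifolds with $b_1>0$ exist in every dimension [Mi].

Let $n=2$. For $k\ge1$ we have $\sigma\ge k+1$ by [DFG, Lemma 6.1], and for $k=0$ we have $\sigma>0$. So always $\nu^2<1$. An integer lies in $\Sigma^\pm_{k,\sigma}$ only if $\nu\in\mathbb Z$, hence only if $\nu=0$. In that case both sets equal $-1-k-2\mathbb N_0$, which contains $-2$ only for $k=1$. ∎

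## 3. Proof of Theorem 2

The idea of using a differential equation satisfied by correlations goes back to Ratner [Ra]. Here the equation comes from (5). All constants in this section are independent of $f\in\mathcal B$.

**Separation of poles.** By (4), only finitely many $k$ produce poles in $\operatorname{Re}z>-B-1$. For these $k$, all but finitely many $f$ have $\nu\in i\mathbb R$ and $|\nu|\ge1$. Hence the real parts of the resonances form a discrete set. Moreover, there is $\delta\in(0,\frac12)$ such that for every $f$:

* all poles of $\gamma_f$ are at distance at least $2\delta$ from the line $\operatorname{Re}z=-B$;
* each pole of $\gamma_f$ to the right of this line is at distance at least $2\delta$ from the other poles of $\gamma_f$.

**A uniform resolvent bound.** Fix $f$, and put $m=\lceil(B+3)/2\rceil$ and $T=1+|p|+|q|$. By Lemma 3,
$$T^{2m}\|u\|_{4m}\le C\|u\|_{6m}\qquad(u\in\mathcal E_f).\tag{9}$$
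Iterating (5) gives $L_+^mL_-^m=Q(X)$ on $\mathcal E_f$, where $Q(-z)=D_1(z)D_2(z)$ and
$$D_1(z)=\prod_{\ell=0}^{m-1}(z+p+2\ell)(z+q+2\ell),\qquad D_2(z)=\prod_{\ell=1}^{m}(z-p+2\ell)(z-q+2\ell).$$

Let $u,v\in\mathcal E_f$ and $F(z)=\langle R(z)u,v\rangle$. By (7), $D_1F$ is holomorphic on $\operatorname{Re}z>-2m$. Since $e^{-tX}L_+=e^{-2t}L_+e^{-tX}$, we have
$$D_1(z)D_2(z)F(z)=\langle R(z+2m)L_-^mu,L_+^mv\rangle-\Big\langle\frac{Q(X)-Q(-z)}{X+z}\,u,v\Big\rangle .$$
This holds first for $\operatorname{Re}z>0$, and then for $\operatorname{Re}z>-2m$ by continuation. The quotient is a polynomial of total degree at most $4m-1$ in $X,z,p,q$. Also $\|R(z+2m)\|_{L^2\to L^2}\le1$ for $\operatorname{Re}z\ge1-2m$. In that half-plane we therefore have
$$|D_1D_2F(z)|\le C(T+|z|)^{4m-1}\|u\|_{4m}\|v\|_{4m}.\tag{10}$$

We claim that
$$|F(z)|\le C\|u\|_{6m}\|v\|_{6m}\tag{11}$$
whenever $\operatorname{Re}z\ge-B-1$ and $z$ is at distance at least $\delta$ from the poles of $\gamma_f$.

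If $|z|\ge C_0T$ with $C_0$ large, then $|D_1D_2(z)|\ge(|z|/2)^{4m}$, and (11) follows from (10).

Suppose $|z|\le C_0T$. Write $D_2(z+\zeta)=\prod_j(\zeta-a_j)$, and consider
$$\zeta\longmapsto(D_1F)(z+\zeta)\prod_j(1-\bar a_j\zeta),\qquad|\zeta|\le1 .$$
Here $\operatorname{Re}(z+\zeta)\ge-B-2\ge1-2m$, so this function is holomorphic. On $|\zeta|=1$ its modulus is $|D_1D_2F(z+\zeta)|$. The maximum principle and (10) give
$$|D_1F(z)|\le CT^{4m}\|u\|_{4m}\|v\|_{4m}.$$
The zeros of $D_1$ are poles of $\gamma_f$, so $|D_1(z)|\ge\delta^{2m}$. Now (9) gives (11).

**The contour shift.** Put $z_0=-B-1$. Then
$$F(z)=\frac{\langle u,v\rangle}{z-z_0}-\frac{\langle(X+z_0)u,v\rangle}{(z-z_0)^2}+\frac{\langle R(z)(X+z_0)^2u,v\rangle}{(z-z_0)^2}.$$
The inverse Laplace transform of the first two terms is $O(e^{-Bt}\|u\|_1\|v\|_0)$. For the third term, apply (11) to $(X+z_0)^2u\in\mathcal E_f$ and move the contour from $\operatorname{Re}z=1$ to $\operatorname{Re}z=-B$. This gives
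$$\langle e^{-tX}u,v\rangle=\sum_{\operatorname{Re}\lambda>-B}\operatorname*{res}_{z=\lambda}e^{zt}F(z)+O\big(e^{-Bt}\|u\|_{6m+2}\|v\|_{6m}\big).$$

By Theorem 1, the polar part of $R(z)$ at $\lambda$ is
$$\frac{\Pi_\lambda}{z-\lambda}-\frac{(X+\lambda)\Pi_\lambda}{(z-\lambda)^{2}},$$
so the residues have the stated form. There are at most $2m$ of them. By (11) on circles of radius $\delta$, each coefficient is $O(\|u\|_{6m}\|v\|_{6m})$.

Since $6m+2<s$, Theorem 2 holds on each $\mathcal E_f$, uniformly in $f$. It is trivial on the constants. By (7) there are no cross terms. The decomposition in Lemma 3 is orthogonal for $\|\cdot\|_s$, so Cauchy–Schwarz gives both assertions for $u,v\in\mathcal A$. They extend to $C^\infty(SM)$ by density. ∎

## 4. All rank one spaces and all homogeneous bundles

### 4.1. Statement

Let $G$ be a connected simple linear Lie group of real rank one, with maximal compact subgroup $K$. Let $\Gamma$ be a torsion-free cocompact lattice. Write
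$$\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathbb RX\oplus\mathfrak n_+$$
for the restricted root decomposition. We normalize $X$ so that the eigenvalues of $\operatorname{ad}X$ on $\mathfrak n_+$ are $1$ and possibly $2$, and we put $\rho=\frac12\operatorname{tr}(\operatorname{ad}X|_{\mathfrak n_+})$. Let $H$ be the centralizer of $X$ in $K$, and choose $w\in K$ with $\operatorname{Ad}(w)X=-X$.

The field $X$ generates the geodesic flow on $\Gamma\backslash G/H$. For a finite-dimensional unitary representation $\eta$ of $H$, let
$$\mathcal R_\eta(\lambda)\subset(\mathcal D'(\Gamma\backslash G)\otimes\eta)^H$$
be the space of generalized resonant states on the associated bundle. For an irreducible unitary representation $\pi$ of $G$, let $\Theta_\pi$ be its Harish-Chandra character and $m(\pi)$ its multiplicity in $L^2(\Gamma\backslash G)$.

Let $P=H\exp(\mathbb RX)N_+$. For $\tau\in\widehat H$ and $\nu\in\mathbb C$, the principal series $I(\tau,\nu)$ consists of the functions $F:G\to V_\tau$ with
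$$F(he^{tX}n_+g)=e^{(\rho+\nu)t}\tau(h)F(g).$$
The group acts by right translation. The *Knapp–Stein kernel* is
$$\kappa_z(he^{tX}n_+n_-)=e^{(\rho+z)t}\tau(h).$$
It is locally integrable for $\operatorname{Re}z<0$. As a distribution it continues meromorphically, with at most simple poles, all in $\frac12\mathbb N_0$ [KS].

Call $(\tau,\nu)$ *singular* if $\kappa_z$ has a pole at $z=\nu$. Call $\pi$ *logarithmic* if its Harish-Chandra module embeds in $I(\tau,\nu)$ for some singular pair. Let $\mathcal L(\tau,\nu)$ be the irreducible $(\mathfrak g,H)$-module generated by a copy of $\tau$ on which $\mathfrak n_-$ acts by zero and $X$ by $\rho+\nu$. For any module $W$, write $W[\lambda]$ for the generalized kernel of $X+\lambda$.

**Theorem 3.** The following hold for every $\eta$ and every $\lambda\in\mathbb C$.

(a) The Jordan blocks of $X$ on $\mathcal R_\eta(\lambda)$ have size at most two. They all have size one unless $\lambda\in-\rho-\frac12\mathbb N_0$.

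(b) We have $\dim\mathcal R_\eta(\lambda)=\sum_\pi m(\pi)a_\pi(\lambda)$, where the integers $a_\pi(\lambda)\ge0$ are determined by
$$\sum_\lambda a_\pi(\lambda)e^{\lambda t}=\int_H\Theta_\pi(he^{-tX})\operatorname{tr}\eta(h)\,dh\qquad(t>0).$$

(c) Each logarithmic $\pi$ with $m(\pi)>0$ determines its singular pair $(\tau_\pi,\nu_\pi)$ uniquely. The number of blocks of size two is
$$\sum_{\pi\text{ logarithmic}}m(\pi)\dim\big(\mathcal L(\tau_\pi,\nu_\pi)[\lambda]\otimes\eta\big)^H .$$

(d) For $G=SO_0(1,n+1)$, a representation with $m(\pi)>0$ is logarithmic if and only if it embeds in some $I(\tau,\nu)$ with $\nu\in\mathbb N_0$ and $w\tau\cong\tau$.

Part (b) is a direct consequence of Osborne's character formula and is close to the zeta function results of [BO, J]. The main new content is (a) and (c). With (b), they determine the geometric multiplicity of every resonance.

### 4.2. Results used

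For a Harish-Chandra module $\pi$, let $J(\pi)$ be the space of distribution vectors killed by some power of $\mathfrak n_-$. This is the Casselman–Jacquet module. Its structure in rank one was studied by Collingwood [Co], whose computations we do not need. We use the following theorems.

1. An irreducible $\pi$ embeds in at least one, and at most finitely many, of the $I(\tau,\nu)$. Embeddings extend to continuous injections of distribution vectors (Casselman, Casselman–Wallach; [W, Chapters 3, 4, 11]).
2. The functor $J$ is exact. This combines exactness of the algebraic Jacquet functor [W, §4.1] with Casselman's automatic continuity theorem [W, §11.4].
3. Osborne's formula, proved by Hecht and Schmid [HS], states in terms of $J(\pi)$ that
$$\Theta_\pi(he^{-tX})=\sum_\lambda e^{\lambda t}\operatorname{tr}\big(h\,|\,J(\pi)[\lambda]\big)$$
whenever $t>0$ and $he^{-tX}$ is regular.

### 4.3. Proof of Theorem 3

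**Step 1. Reduction to $J(\pi)$.** In the definition of $\mathcal R_\eta(\lambda)$, the wavefront condition is equivalent to annihilation by a power of $\mathfrak n_-$. The argument is that of [DFG, §5.2]. The $\mathfrak n_-$-derivatives of total weight $j$ of a state in $\mathcal R_\eta(\lambda)$ form a generalized resonant state at $\lambda+j$ on another homogeneous bundle. They therefore vanish when $\operatorname{Re}\lambda+j>0$. Conversely, the equations $(X+\lambda)^ju=0$ and $\mathfrak n_-^ju=0$ imply $\operatorname{WF}(u)\subset E_u^*$ by microlocal ellipticity.

Decompose $L^2(\Gamma\backslash G)$ into irreducible summands. The projections commute with $\mathfrak g$ and $H$ and extend to distributions. So they preserve the finite-dimensional space $\mathcal R_\eta(\lambda)$. Hence, compatibly with $X$,
$$\mathcal R_\eta(\lambda)\cong\bigoplus_\pi\mathbb C^{m(\pi)}\otimes\big(J(\pi)[\lambda]\otimes\eta\big)^H,\tag{12}$$
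with finitely many nonzero terms.

**Step 2. Principal series.** The space $P\backslash G$ is the union of the open cell $N_-$ and the point $Pw$. Restriction to $N_-$ gives an exact sequence of $(\mathfrak g,H)$-modules
$$0\to\mathcal M(\tau,\nu)\to J(I(\tau,\nu))\to\mathcal P(\tau,\nu)\to0.\tag{13}$$
Here $\mathcal M$ consists of the distributions supported at $Pw$, and $\mathcal P$ of the $V_\tau$-valued polynomials on $N_-$.

To verify this, use the chart $x\mapsto Pwx$, $x\in N_+$. In it, $X$ acts on $I(\tau,z)$ as
$$X=-\mathsf E-\rho-z,\tag{14}$$
where $\mathsf E$ is the weighted Euler field. Since $\mathsf E\delta_0=-2\rho\delta_0$, the operator $X$ is diagonalizable on $\mathcal M(\tau,\nu)$, with eigenvalues in $\rho-\nu+\mathbb N_0$. The lowest eigenspace is the irreducible $H$-module $w\tau$, and it generates $\mathcal M$. As $\mathfrak n_-$ lowers eigenvalues, $\mathcal M\subset J(I(\tau,\nu))$.

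On the open cell, $\mathfrak n_-$ acts by left-invariant vector fields. The distributions there that are killed by a power of $\mathfrak n_-$ are exactly the polynomials. A polynomial has at most a power singularity at $Pw$, so it extends to a distribution $u$. For large $j$, the space $\mathfrak n_-^ju$ is a finite-dimensional subspace of $\mathcal M$, so $u\in J(I(\tau,\nu))$. This proves (13).

On polynomials of weighted degree $j$, $X$ acts by $\rho+\nu+j$. Every nonzero submodule of $\mathcal P$ contains a nonzero constant, by differentiation, and hence contains all constants. The constants therefore generate the unique irreducible submodule, which is $\mathcal L(\tau,\nu)$.

By (13), $X$ acts locally finitely on $J(I(\tau,\nu))$. Let $\mathcal N$ be its nilpotent part. It commutes with $H$, and it commutes with $\mathfrak g$ because $\operatorname{ad}X$ is semisimple. It vanishes on both $\mathcal M$ and $\mathcal P$. Thus $\mathcal N^2=0$, and $\mathcal N$ is induced by a module map
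$$\overline{\mathcal N}:\mathcal P(\tau,\nu)\to\mathcal M(\tau,\nu).$$

Write $\kappa_z=\kappa^{-1}/(z-\nu)+\kappa^0+\cdots$ near $z=\nu$. For $e\in V_\tau$, the distribution $\kappa^0e$ extends the constant $e$. In the chart we have $(\mathsf E+2\rho+2z)\kappa_z=0$. Comparing Laurent coefficients and using (14) gives
$$\overline{\mathcal N}e=(X-\rho-\nu)\kappa^0e=2\kappa^{-1}e .$$
So $\overline{\mathcal N}$ is nonzero on the constants exactly when $(\tau,\nu)$ is singular. In that case $\overline{\mathcal N}$ is injective, because a nonzero kernel would contain the constants.

From now on $\pi$ is irreducible and unitary, with $m(\pi)>0$.

**Step 3. If $\mathcal NJ(\pi)\ne0$, then $\pi$ is logarithmic.** Choose an embedding $\pi\subset I(\tau,\nu)$ with $\operatorname{Re}\nu$ maximal. On the submodule $\mathcal NJ(\pi)$, the operator $X$ is diagonalizable with eigenvalues in $\rho+\nu+\mathbb N_0$. Let $\rho+\nu+j$ be the lowest one. Its eigenspace is killed by $\mathfrak n_-$. Choose an irreducible $H$-subspace $U$ of it.

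The space $\pi(w)U$ is fixed by $N_+$, and $X$ acts on it by $-(\rho+\nu+j)$. Since $\pi$ is unitary, the matrix coefficients
$$g\mapsto\langle\pi(g)v,\pi(w)u\rangle,\qquad u\in U,$$
define an embedding of $\pi$ in some $I(\tau',\bar\nu+j)$. Maximality forces $j=0$. So $\overline{\mathcal N}$ is nonzero on the constants, and $(\tau,\nu)$ is singular.

**Step 4. If $\pi\subset I(\tau,\nu)$ with $(\tau,\nu)$ singular, then $\mathcal NJ(\pi)\cong\mathcal L(\tau,\nu)$ and $w\tau\cong\tau$.** Let $\mathcal P_\pi$ be the image of $J(\pi)$ in $\mathcal P(\tau,\nu)$. Since $\overline{\mathcal N}$ is injective, $\mathcal NJ(\pi)\cong\mathcal P_\pi$.

We first show that $\mathcal P_\pi$ contains the constants. Choose a $K$-finite vector $v\in\pi$ whose image $F\in I(\tau,\nu)$ has $F(1)\ne0$. Viewed in $L^2(\Gamma\backslash G)$, $v$ is a component of a smooth section of a homogeneous bundle. So $R(z)v$ continues meromorphically as a distribution vector of $\pi$. Its residues lie in $J(\pi)$ by Step 1. For large $\operatorname{Re}z$, its restriction to the open cell is
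$$x\longmapsto\int_0^\infty e^{-(z+\rho+\nu)t}F(e^{tX}xe^{-tX})\,dt .$$
Locally uniformly in $x\in N_-$, we have $F(e^{tX}xe^{-tX})=F(1)+O(e^{-t})$. So the residue at $z=-\rho-\nu$ restricts to the nonzero constant $F(1)$. Hence $\mathcal P_\pi$ contains all constants.

We next show that $\mathcal P_\pi$ is generated by the constants. The number $\nu$ is real, so Hermitian duality makes $\pi$ a quotient of $I(\tau,-\nu)$. By exactness, $J(I(\tau,-\nu))\to J(\pi)$ is onto. By Step 2, $\mathcal NJ(\pi)$ therefore lies in the image $W$ of $\mathcal M(\tau,-\nu)$.

The module $W$ is generated by its $(\rho+\nu)$-eigenspace, which is a quotient of the irreducible $H$-module $w\tau$. The submodule $\mathcal NJ(\pi)\cong\mathcal P_\pi$ meets this eigenspace in a copy of $\tau$. It follows that $w\tau\cong\tau$ and $\mathcal NJ(\pi)=W$. Thus $\mathcal P_\pi$ is generated by the constants, and $\mathcal P_\pi=\mathcal L(\tau,\nu)$.

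**Step 5. Parts (a)–(c).** Under (12), $X+\lambda$ acts as $\mathcal N$. Since $\mathcal N^2=0$, blocks have size at most two, and the number of blocks of size two is the rank of $\mathcal N$. Steps 3 and 4 give the formula in (c). The singular pair is unique because $\mathcal L(\tau,\nu)$ determines $(\tau,\nu)$. Singular pairs have $\nu\in\frac12\mathbb N_0$, which completes (a).

By (13), $\dim J(\pi)[\lambda]$ grows at most polynomially in $|\lambda|$. So Osborne's formula can be integrated term by term against $\operatorname{tr}\eta(h)$. Together with (12), this gives (b).

**Step 6. Part (d).** For $G=SO_0(1,n+1)$ and suitable coordinates $N_+\cong\mathbb R^n$, the kernel is [KS]
$$\kappa_z(wx)=|x|^{-n-2z}\,\tau(r_0r_x),$$
where $r_x$ is the reflection in $x^\perp$ and $r_0$ is a fixed reflection. Taylor expansion of a test function shows that $\kappa_z$ has a pole at $\nu$ exactly when
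$$\int_{S^{n-1}}\tau(r_0r_x)\,Q(x)\,dx\ne0$$
for some homogeneous polynomial $Q$ of degree $2\nu$. Since $r_{-x}=r_x$, this forces $\nu\in\mathbb N_0$. With Step 4, this proves necessity.

Conversely, suppose $w\tau\cong\tau$ and $\nu\in\mathbb N_0$. By the Knapp–Stein criterion, $I(\tau,0)$ is reducible if $\tau(r_0r_x)$ has mean zero on the sphere. But the unitary principal series of $SO_0(1,n+1)$ are all irreducible (see [KS] for both facts). So the mean is nonzero, and $Q=|x|^{2\nu}$ shows that $(\tau,\nu)$ is singular. ∎
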